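# Emptiness formation in the Lieb–Liniger gas: the ground-state rate and a third-order transition at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading asymptotics of the probability that a long interval contains no particle in the repulsive Lieb–Liniger Bose gas. The result holds at every coupling, in the ground state and uniformly at low temperature. In the ground state it proves the Khanikati–Abanov conjecture. At low temperature the rate is the value of an obstacle problem and has a third-order phase transition, previously known only for free fermions.

## 1. Introduction and results

The Lieb–Liniger gas [LL] consists of bosons on a ring of length $L$ with Hamiltonian
$$H_N=-\sum_j\partial_{x_j}^2+2c\sum_{j<k}\delta(x_j-x_k),\qquad c>0.$$
Its *emptiness formation probability* is the probability that $(0,R)$ contains no particle.

### Previous results

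For $c=\infty$ the particle positions are those of free fermions. In the ground state the probability is then the sine kernel determinant, whose asymptotics are classical [DIZ, DIKZ]. At positive temperature it is the determinant of Its, Izergin, Korepin and Slavnov [IIKS]. Xu [X] found its joint asymptotics for large $R$ and low temperature, and discovered a third-order transition. Free fermions in higher dimensions are studied in [FF].

For $c<\infty$, Its, Korepin and Waldron [IKW] conjectured a ground-state rate in 1995, starting from a determinant with operator-valued "dual fields". Their formula disagrees with hydrodynamics at weak coupling [YK]. Khanikati and Abanov [KA] conjectured a different rate, and later derived it under unproved hydrodynamic assumptions [AK].

The recent preprint [QC] also concerns emptiness in the Bose gas. I have not been able to consult its text and cannot assess its overlap with this paper. I know of no earlier result or conjecture for the low-temperature crossover at finite $c$.

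### Setting

Fix $c,q>0$ and put $J=[-q,q]$. Let $K(x)=c/(\pi(x^2+c^2))$. The same letter denotes convolution with this function, so $K=e^{-c|D|}$ with $D=-i\,d/dx$. Let $\varrho$ and $h$ vanish off $J$ and satisfy
$$\varrho-K\varrho=\frac1{2\pi},\qquad h-Kh=\mu-x^2\qquad\text{on }J,$$
where $\mu$ is fixed by $h(\pm q)=0$. Then $\rho=\int\varrho$ and $\mu$ are the density and chemical potential at Fermi rapidity $q$. The dressed energy is $\varepsilon=x^2-\mu-Kh$.

For $\beta<\infty$, let $P_L(R,\beta)$ be the emptiness probability in the grand canonical Gibbs state with parameters $(\beta,\mu)$. For $\beta=\infty$, use the $N$-particle ground state with $N/L\to\rho$.

Put $A=|D|(1-e^{-c|D|})$ and $\mathcal E(u)=\langle u,Au\rangle$, and define
$$S(R,\beta)=\max\Big\{\frac R{2\pi}\int u-\frac1{4\pi}\mathcal E(u)\ :\ u\in H^{1/2}(\mathbb R),\ 0\le u\le\beta h\Big\}.\tag{1.1}$$
For $\beta=\infty$ the upper constraint means that $u$ vanishes off $J$.

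**Theorem 1.** There are $R_0,\beta_0,C$, depending only on $c$ and $q$, such that for $R\ge R_0$, $\beta_0\le\beta\le\infty$ and $S=S(R,\beta)$,
$$-S-C(R+S^{3/4})\le\liminf_{L\to\infty}\log P_L(R,\beta)\le\limsup_{L\to\infty}\log P_L(R,\beta)\le-S+CR.$$
Moreover $S\asymp R\min(R,\beta)$. Hence both bounds are $-S(1+o(1))$ whenever $\min(R,\beta)\to\infty$.

**Theorem 2.**

(a) *Ground state.* We have $S(R,\infty)=\frac{R^2}8\int_Jx\,\mathfrak g(x)\,dx$, where
$$\int_J\mathfrak g(y)\log\Big(1+\frac{c^2}{(x-y)^2}\Big)dy=4x,\qquad x\in J.$$
This is the rate conjectured in [KA].

(b) *Phase transition.* For $\beta<\infty$ we have $S(R,\beta)=\beta^2S(R/\beta,1)$. Put
$$r_*=(Ah)(0)>0,\qquad \sigma=\frac6\pi\int_q^\infty\frac{\varepsilon(y)}{y^4}dy>0,\qquad S_{\rm th}(r)=\frac r{2\pi}\int h-\frac{\mathcal E(h)}{4\pi}.$$
Then $S(r,1)=S_{\rm th}(r)$ for $r\ge r_*$, while
$$S(r,1)=S_{\rm th}(r)+\frac{(r_*-r)^3}{12\sigma}(1+o(1))\qquad\text{as }r\uparrow r_*.$$

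Setting $c=\infty$ gives $r_*=4q/\pi$ and $\sigma=4/(\pi q)$. These values reproduce the critical curve and the cubic term of [X]. We do not obtain subleading terms, such as the Painlevé II correction found there for $c=\infty$.

The proof first allows particles to sit at the two endpoints of the interval, with special weights. The resulting quantity is an average of ordinary Fredholm determinants (Section 2). We find their asymptotics in Sections 3 and 4, and remove the endpoint particles in Section 5.

### Results used from the Bethe ansatz

Put $f(\xi,\eta)=1+ic/(\xi-\eta)$. When the arguments are lists, $f$ denotes the product over all pairs. For $x_1\le\dots\le x_N$ let
$$\chi_\lambda(x)=\sum_{\pi\in S_N}\prod_{j<k}f(\lambda_{\pi j},\lambda_{\pi k})\,e^{i\sum_j\lambda_{\pi j}x_j}.$$
Write $\lambda_{jk}=\lambda_j-\lambda_k$ and $\nu_\lambda=L^{-1}\sum_j\delta_{\lambda_j}$.

**(B1)** [Do] The $\chi_\lambda$ with distinct real $\lambda_j$ satisfying $e^{iL\lambda_j}=\prod_{k\ne j}\frac{\lambda_{jk}+ic}{\lambda_{jk}-ic}$ form an orthogonal eigenbasis of $H_N$.

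**(B2)** [Ko] With $Z_j=L+2\pi\sum_kK(\lambda_{jk})$, these eigenfunctions satisfy
$$\int_{0<x_1<\dots<x_N<L}|\chi_\lambda|^2=\prod_{j\ne k}f(\lambda_j,\lambda_k)\,\det\big[Z_j\delta_{jk}-2\pi K(\lambda_{jk})\big].$$

**(B3)** For $\beta<\infty$, let $\varepsilon_\beta$ be the unique solution, with $\varepsilon_\beta-x^2$ bounded, of
$$\varepsilon_\beta=x^2-\mu-\beta^{-1}K\log(1+e^{-\beta\varepsilon_\beta}).\tag{1.2}$$
Put $\vartheta=(1+e^{\beta\varepsilon_\beta})^{-1}$. If $\lambda$ is drawn with the Gibbs weights, then $\nu_\lambda$ converges weakly in probability to the density $\varrho_\beta$ solving $\varrho_\beta=\vartheta(\frac1{2\pi}+K\varrho_\beta)$. This is the Yang–Yang equilibrium [YY], made rigorous by the large deviation analysis of [DLP] together with (B1).

For ground states the same convergence holds with $\vartheta=1_J$, and is elementary. The map $x\mapsto x+2\int\arctan\frac{x-y}c\,d\nu_\lambda(y)$ has derivative $1+2\pi K\nu_\lambda\ge1$ and sends $\lambda_j$ to $\frac{2\pi}L(j-\frac{N+1}2)$. So the $\nu_\lambda$ are tight, and every limit point solves the equation for $\varrho$ on some symmetric interval. By the Neumann series, the mass of that solution increases strictly with the interval. The interval is therefore $J$.

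## 2. An exact determinant formula

Let $\psi(x)$ be the Bose annihilation field, and let $\Pi$ project onto configurations with no particle in $(0,R)$. For a normalized state $\Psi$ define
$$\widetilde P(R)=\sum_{n_0,n_1\ge0}\frac{c^{-n_0-n_1}}{n_0!^2\,n_1!^2}\,\big\|\Pi\,\psi(0)^{n_0}\psi(R)^{n_1}\Psi\big\|^2.\tag{2.1}$$
The term $n_0=n_1=0$ is the emptiness probability. Define the real kernel
$$V_\alpha(x,y)=\frac{\sin\frac R2(x-y)}{\pi(x-y)}+\frac1\pi\operatorname{Im}\frac{e^{i(R(x+y)/2+\alpha)}}{x-y+ic}.$$
A kernel of this form occurs in Johansson's work on non-intersecting Brownian motions [J]. With $E(x)=e^{i(Rx+\alpha)/2}$ and $x^\pm=x\pm ic/2$, it reads
$$V_\alpha(x,y)=\frac1{2\pi i}\sum_{\epsilon,\epsilon'=\pm}\frac{\epsilon\,E(x)^\epsilon E(y)^{-\epsilon'}}{x^\epsilon-y^{\epsilon'}}.\tag{2.2}$$

**Proposition 3.** In the eigenstate $\lambda$, with $\omega_\lambda=\sum_j(2\pi/Z_j)\delta_{\lambda_j}$,
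$$\widetilde P_\lambda(R)=\frac1{\det(I-K)_{L^2(\omega_\lambda)}}\int_0^{2\pi}\det(I-V_\alpha)_{L^2(\omega_\lambda)}\,\frac{d\alpha}{2\pi}.$$

*Proof.* Put $\ell=L-R$ and define a measure on ordered $N$-tuples by
$$\int F\,dm_\ell=\sum_{n_0+n_1\le N}\frac{c^{-n_0-n_1}}{n_0!^2n_1!^2}\int_{0<y_1<\dots<y_{N-n_0-n_1}<\ell}F(0^{n_0},y,\ell^{n_1})\,dy,$$
where exponents denote repetition. By translation invariance, $\widetilde P_\lambda$ is $\int|\chi_\lambda|^2dm_\ell$ divided by the integral in (B2). For $\ell=\infty$ we keep only the terms with $n_1=0$.

*Step 1: the half-line.* The Hall–Littlewood Cauchy identity [M, III (2.1), (4.4)] in $N$ variables states that
$$\sum_\kappa\frac{(1-t)^{N-m_0}}{[m_0]_t!^2\prod_{i\ge1}[m_i]_t!}R_\kappa(x)R_\kappa(y)=\prod_{j,k}\frac{1-tx_jy_k}{1-x_jy_k}.$$
Here $\kappa_1\ge\dots\ge\kappa_N\ge0$ has $m_i$ parts equal to $i$, and $[m]_t!=\prod_{j=1}^m\frac{1-t^j}{1-t}$. The polynomial $R_\kappa(x)$ is the sum of $x^\kappa\prod_{j<k}\frac{x_j-tx_k}{x_j-x_k}$ over permutations of $x$.

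Take $t=e^{-c\delta}$, $x_j=e^{i\delta\xi_j}$ and $y_j=e^{-i\delta\eta_j}$, with distinct parameters satisfying $\operatorname{Im}\xi_j>0>\operatorname{Im}\eta_j$. The left side is a Riemann sum with exponentially decaying integrand. Partitions with a repeated positive part contribute $O(\delta)$. Letting $\delta\to0$ gives
$$\int\chi_\xi\,\chi_{-\eta}\,dm_\infty=c^{-N}f(\xi,\eta).\tag{2.3}$$

*Step 2: the interval.* The integral of $e^{i\sum k_jx_j}$ against $m_\infty$ in $n$ variables is the rational function
$$I(k_1,\dots,k_n)=\sum_{n_0\le n}\frac{c^{-n_0}}{n_0!^2}\prod_{j>n_0}\frac i{k_j+\dots+k_n}.$$
The usual formula for the integral of an exponential over a simplex gives, for generic $k$,
$$\int e^{i\sum k_jx_j}dm_\ell=\sum_{n=0}^NI(k_1,\dots,k_n)\,e^{i\ell(k_{n+1}+\dots+k_N)}\,I(-k_N,\dots,-k_{n+1}).$$

Insert this into $\int\chi_\xi\chi_{-\eta}\,dm_\ell$. Group the permutations by the sublists $\xi',\eta'$ in the first $n$ positions, and call their complements $\xi'',\eta''$. The factors linking the two groups are $f(\xi',\xi'')f(\eta'',\eta')$. By (2.3), which is an identity of rational functions, the sums within the groups are $c^{-n}f(\xi',\eta')$ and $c^{n-N}f(\eta'',\xi'')$.

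Writing $w=\xi\cup\eta$ and $B=\xi''\cup\eta'$, we obtain
$$\int\chi_\xi\chi_{-\eta}\,dm_\ell=c^{-N}e^{-i\ell\sum\eta_j}\,[z^N]\mathcal A(z),\qquad \mathcal A(z)=\sum_{B\subset w}z^{|B|}e^{i\ell\sum_Bw_j}f(B^c,B).\tag{2.4}$$

*Step 3: the determinant.* Sums of this type are determinants; compare [KM]. For polynomials $p$ of degree less than $2N$, put
$$\Phi_p(w)=p(w+ic/2)+ze^{i\ell w}p(w-ic/2).$$
By multilinearity and the Vandermonde formula, $\mathcal A(z)$ is the determinant of $p\mapsto(\Phi_p(w_j))_{j\le2N}$ divided by its value at $z=0$. As $\xi,\eta\to\lambda$, the functionals become $\Phi_p(\lambda_j)$ and $\Phi_p'(\lambda_j)$. Changes of basis independent of $z$ do not affect the ratio.

Let $Q(w)=\prod_j(w-\lambda_j)$ and use coordinates $a_k,b_k$ defined by
$$p(w)=Q(w-\tfrac{ic}2)Q(w+\tfrac{ic}2)\sum_k\Big(\frac{a_k}{w-\lambda_k-ic/2}+\frac{b_k}{w-\lambda_k+ic/2}\Big).$$
With $\mathfrak a(w)=e^{i\ell w}Q(w-ic)/Q(w+ic)$ we get
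$$\frac{\Phi_p(w)}{Q(w)Q(w+ic)}=\sum_k\Big(\frac{a_k+z\mathfrak a(w)b_k}{w-\lambda_k}+\frac{b_k}{w-\lambda_k+ic}+\frac{z\mathfrak a(w)a_k}{w-\lambda_k-ic}\Big).$$

Take as functionals the residue and the constant term of this expression at each $\lambda_j$. The residue is $a_j+z\mathfrak a_jb_j$, where $\mathfrak a_j=\mathfrak a(\lambda_j)$. Taking the Schur complement gives $\mathcal A(z)=\det M(z)/\det M(0)$, with
$$M_{jk}(z)=z\frac{\mathfrak a_j-\mathfrak a_k}{\lambda_{jk}}+\frac1{\lambda_{jk}+ic}-\frac{z^2\mathfrak a_j\mathfrak a_k}{\lambda_{jk}-ic}.$$
On the diagonal the first term means $z\mathfrak a'(\lambda_j)$.

Cauchy's formula gives $1/\det M(0)=(ic)^N\prod_{j\ne k}f(\lambda_j,\lambda_k)$. Also $\prod_j\mathfrak a_j=(-1)^Ne^{i\ell\sum\lambda_j}$. Hence (2.4) becomes
$$\int|\chi_\lambda|^2dm_\ell=\prod_{j\ne k}f(\lambda_j,\lambda_k)\ [z^0]\det\Big[\frac{-iM_{jk}(z)}{z\mathfrak a_j}\Big].$$
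By (B1), $\mathfrak a_j=-e^{-iR\lambda_j}$, and direct differentiation gives $\mathfrak a'(\lambda_j)=i(Z_j-R)\mathfrak a_j$. For $z=e^{-i\alpha}$, multiplying the $(j,k)$ entry by $E(\lambda_k)/E(\lambda_j)$ turns the last matrix into $Z_j\delta_{jk}-2\pi V_\alpha(\lambda_j,\lambda_k)$. Dividing by (B2) finishes the proof. ∎

We now take $L\to\infty$. Since $\omega_\lambda=\nu_\lambda/(\frac1{2\pi}+K\nu_\lambda)$, we have $\omega_\lambda\to\vartheta\,dx$ weakly in probability. By Hadamard's inequality, the Fredholm series of a bounded continuous kernel is weakly continuous in the underlying finite measure. Therefore, in probability,
$$\widetilde P_\lambda(R)\to\widetilde P(R,\beta):=\frac{\int_0^{2\pi}\Delta(R,\alpha)\,d\alpha/2\pi}{\det(I-K)_{L^2(\vartheta dx)}},\qquad\Delta(R,\alpha)=\det(I-V_\alpha)_{L^2(\vartheta dx)}.\tag{2.5}$$
The denominator is positive because $\sqrt\vartheta K\sqrt\vartheta$ is compact and $e^{-c|k|}<1$ for $k\ne0$.

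Let $\widetilde P_L$ be the average of $\widetilde P_\lambda$ in our state. The emptiness probability of an eigenstate is at most $\min(1,\widetilde P_\lambda)$. Bounded convergence and Fatou's lemma thus give
$$\limsup_LP_L(R,\beta)\le\widetilde P(R,\beta)\le\liminf_L\widetilde P_L(R,\beta).\tag{2.6}$$

## 3. The obstacle problem

### The dressed energy

On $J$, the odd function $h'$ solves $h'-Kh'=-2x$. Since $K(x-y)>K(x+y)$ for $x,y>0$, the Neumann series gives $\varepsilon'(x)\ge2x$ for all $x>0$. Hence $h=\varepsilon_-$, the negative part of $\varepsilon$, and $h>0$ inside $J$.

Next, $\|\varepsilon_\beta-\varepsilon\|_\infty=O(\beta^{-2})$. Indeed, the right side of (1.2) defines an order-preserving map $\mathcal T$ with $\mathcal T\varepsilon\le\varepsilon$. Let $\zeta$ be the bounded solution of $\zeta=1+K(1_{2J}\zeta)$ and put $e=\varepsilon-C\beta^{-2}\zeta$. For large $\beta$,
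$$\beta^{-1}\log(1+e^{-\beta e})\le h+C\beta^{-2}1_{2J}\zeta+2\beta^{-1}e^{-\beta|\varepsilon|}.$$
The last term has $L^1$ norm $O(\beta^{-2})$, so $\mathcal Te\ge e$ if $C$ is large. Monotone iteration gives $e\le\varepsilon_\beta\le\varepsilon$.

Consequently, for large finite $\beta$,
$$(1-\vartheta)e^{\beta h}=\frac{e^{O(1/\beta)}}{1+e^{-\beta|\varepsilon|}}\in[\tfrac13,2],\qquad\vartheta\le2e^{-\beta\varepsilon_+}\le Ce^{-x^2}.\tag{3.1}$$

### The operator $A$

Adding the kernels of $|D|$ and $-|D|K$ gives
$$Au(x)=\mathrm{p.v.}\!\int(u(x)-u(y))\,\kappa(x-y)\,dy,\qquad\pi\kappa(x)=\frac{c^2}{x^2(x^2+c^2)}+\frac{2c^2}{(x^2+c^2)^2}.\tag{3.2}$$
The kernel $\kappa$ is positive and decreases with $|x|$. On functions supported in $J$, $\mathcal E^{1/2}$ is equivalent to the $H^{1/2}$ norm.

We have $(1-K)h=\varepsilon_++\mu-x^2$. The operator $\partial_x^2|D|$ has the finite-part kernel $-6/(\pi x^4)$, which annihilates quadratic polynomials. Thus
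$$(Ah)''(x)=-\frac6\pi\int\frac{\varepsilon_+(y)}{(x-y)^4}dy<0,\qquad|x|<q.\tag{3.3}$$
So on $(-q,q)$ the function $Ah$ is analytic, even, and strictly decreasing in $|x|$. Its maximum $r_*$ is positive because $\langle h,Ah\rangle>0$.

**Lemma 4.** The maximizer $u$ in (1.1) is unique, even and Hölder continuous. There is $a\in[0,q]$, with $a=q$ if $\beta=\infty$, such that the following hold.

1. $u\ge\min(\beta,R/r_*)\,h$, and $u=\beta h$ on $a<|x|<q$.
2. On $(-q,q)$, $R-Au$ is a nonnegative function that is nondecreasing in $|x|$ and vanishes on $(-a,a)$. For $a<x_1<x<q$ it is at least $\beta(Ah(x_1)-Ah(x))$ at $x$.
3. Along any sequence of parameters with $\beta_n<\infty$ and $a_n\to a$, we have $\liminf_n(h-u_n/\beta_n)(x)>0$ for $0<x<a$. Each function $h-u_n/\beta_n$ is nonincreasing in $|x|$.

*Proof.* First drop the constraint $u\ge0$, keeping the support in $J$. For $\beta=\infty$ the maximizer solves $Au=R$ on $(-q,q)$. For $\beta<\infty$ put $v=\beta h-u$ and $\phi=\beta Ah-R$. The functional equals
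$$\beta^2S_{\rm th}(R/\beta)+\frac1{2\pi}\Big(\int\phi v-\frac12\mathcal E(v)\Big),\qquad v\ge0.\tag{3.4}$$
It has a unique maximizer by strict concavity and coercivity.

By (3.2), (3.3) and the Riesz and Hardy–Littlewood inequalities, symmetric decreasing rearrangement does not decrease (3.4). So $v$ is symmetric decreasing, and $\{v>0\}=(-a,a)$ for some $a$. The variational conditions say that $R-Au=Av-\phi$ is a nonnegative measure on $(-q,q)$ vanishing on $(-a,a)$. It has no atoms because it lies locally in $H^{-1/2}$. For $|x|>a$, the function $Av=-\kappa*v$ is nondecreasing in $|x|$. Together with (3.3), this proves (2).

For regularity, recall that $|D|\big(\sqrt{(1-x^2)_+}\,U_n\big)=(n+1)U_n$ on $(-1,1)$, where $U_n$ are the Chebyshev polynomials of the second kind. If $0<a<q$, then $|D|v=\phi+|D|Kv$ on $(-a,a)$, and the right side is analytic on $[-a,a]$. Expanding it shows that $v$ is $\sqrt{(a^2-x^2)_+}$ times an analytic function. If $a=q$, the same argument applies to $u$.

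Let $\delta=\min(\beta,R/r_*)$. A negative minimum of $u-\delta h$ would lie in $(-a,a)$, and (3.2) would give $A(u-\delta h)<0$ there. But $A(u-\delta h)\ge R-\delta r_*\ge0$ on $(-a,a)$. This proves (1), and shows that the dropped constraint holds.

Suppose (3) fails at $x_1$. By Helly's theorem, a subsequence of $v_n/\beta_n$ converges boundedly to some $\bar v\ge0$ vanishing for $|x|\ge x_1$. Then $(A\bar v)'=(Ah)'$ on $(x_1,a)$. The left side is nonnegative and the right side is negative, a contradiction. ∎

Since $S$ is a maximum of affine functions of $R$, it is convex in $R$, and
$$\partial_RS=\frac1{2\pi}\int u\quad\text{for almost every }R.\tag{3.5}$$
Testing (1.1) with $\delta h$ gives $S\ge\frac{R\delta}{4\pi}\int h$. Also $S\le\frac{R\beta}{2\pi}\int h$ and $S\le R^2S(1,\infty)$. Hence $S\asymp R\min(R,\beta)$.

*Proof of Theorem 2.* (a) If $Au_1=1$ on $(-q,q)$ and $u_1=0$ elsewhere, then $S(R,\infty)=\frac{R^2}{4\pi}\int u_1$. The Fourier transform of $\log(1+c^2/x^2)$ is $2\pi(1-e^{-c|k|})/|k|$. So its convolution with $\mathfrak g=-\frac2\pi u_1'$ is odd and has derivative $4Au_1=4$ on $(-q,q)$. Integration by parts gives $\frac18\int x\mathfrak g=\frac1{4\pi}\int u_1$.

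(b) The scaling is clear, so take $\beta=1$. If $r\ge r_*$, then $\phi\le0$ and $v=0$.

Now let $t=r_*-r\downarrow0$. Since $\frac12\mathcal E(v)\le t\int v$, we have $v\to0$, and Lemma 4(3) forces $a\to0$. By (3.3), $\phi=t-\sigma x^2+O(x^4)$. For $v$ supported in $[-\delta,\delta]$, scaling gives
$$0\le\langle v,|D|Kv\rangle\le C\|v\|_1^2\le C\delta^2\langle v,|D|v\rangle.$$
So, up to a factor $1+o(1)$, the maximum of the bracket in (3.4) is
$$\max_{v\ge0}\Big(\int(t-\sigma x^2)v-\frac12\langle v,|D|v\rangle\Big).$$
This is attained at $v=\frac\sigma3(b^2-x^2)_+^{3/2}$ with $b^2=2t/\sigma$, because $|D|v-(t-\sigma x^2)=\sigma|x|\sqrt{(x^2-b^2)_+}$. Its value is $\pi t^3/(6\sigma)$. ∎

## 4. Asymptotics of the determinant

**Proposition 5.** For $R\ge R_0$ and $\beta_0\le\beta\le\infty$, we have $\log\widetilde P(R,\beta)=-S(R,\beta)+O(R)$ uniformly.

We adapt the method of integrable operators [IIKS] and the $g$-function method [DIZ]. An $L^2$ estimate takes the place of local parametrices.

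### A Riemann–Hilbert problem on two lines

For $m=(m_+,m_-)\in L^2(\mathbb R)^2$ put
$$\mathcal Cm(w)=\frac1{2\pi i}\sum_\epsilon\int\frac{m_\epsilon(y)}{y^\epsilon-w}dy.$$
These are exactly the functions of Hardy class $H^2$ in each of the three components of $\mathbb C\setminus(\mathbb R\pm ic/2)$.

For a function $F$ write $\vec F(x)=(F(x^+),F(x^-))^T$. Let $\vec F_\pm$ denote the boundary values from above and below, and let $C_\pm m$ be those of $\mathcal Cm$. Then
$$C_\pm=\pm\mathsf P_\pm+\mathsf B,$$
where $\mathsf P_\pm$ project onto positive and negative frequencies. The operator $\mathsf B$ is off-diagonal, with kernels $1/(2\pi i(y-x\mp ic))$.

Put $\mathbf e=\sqrt\vartheta\,(E^{-1},E)^T$ and $\mathbf d=\sqrt\vartheta\,(E,-E^{-1})^T$. By (2.2) and $\mathbf d^T\mathbf e=0$,
$$\mathsf V:=\sqrt\vartheta\,V_\alpha\sqrt\vartheta=-\mathbf d^TC_-\mathbf e.$$
By (3.1) this operator is trace class and smooth in $R$, and $\Delta=\det(I-\mathsf V)$.

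If $p$ is a polynomial and $(I-\mathsf V)\varphi=\mathbf d^T\vec p$, then $F=p-\mathcal C(\mathbf e\varphi)$ satisfies $\mathbf d^T\vec F_-=\varphi$. Hence
$$\vec F_+=G\vec F_-,\qquad G=I-\mathbf e\mathbf d^T=\begin{pmatrix}1-\vartheta&\vartheta E^{-2}\\-\vartheta E^2&1+\vartheta\end{pmatrix}.\tag{4.1}$$
If $\Delta=0$, this construction gives a nonzero solution with $p=0$. If $\Delta\ne0$, it gives solutions for $p=1$ and $p=w$, with expansions
$$1+\frac{a_1}w+\frac{a_2}{w^2}+\cdots\qquad\text{and}\qquad w+\frac{b_1}w+\cdots\qquad(w\to i\infty).$$
In the second case we claim that
$$\partial_R\log\Delta=-\frac{a_2+b_1}{2c}.\tag{4.2}$$

Indeed, $(x^\epsilon)^2-(y^{\epsilon'})^2=x^2-y^2+ic(\epsilon x-\epsilon'y)$, so (2.2) gives
$$\partial_R\mathsf V(x,y)=-\frac{x^2-y^2}{2c}\mathsf V(x,y)+\frac1{4\pi ic}\sum_{\epsilon,\epsilon'}d_\epsilon(x)e_{\epsilon'}(y)\,(x^\epsilon+y^{\epsilon'}).$$
The first term does not contribute to $-\operatorname{tr}(I-\mathsf V)^{-1}\partial_R\mathsf V$, since conjugation by $e^{itx^2}$ preserves $\Delta$. The second term has rank at most two, and expanding $\mathcal C(\mathbf e\varphi)$ at infinity identifies its contribution with (4.2).

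### The $g$-function

Let $u$ be as in Lemma 4, and put
$$U(w)=\frac1{2\pi i}\int\frac{u(y)}{y-w}dy,\qquad g(w)=U(w+\tfrac{ic}2)-U(w-\tfrac{ic}2).$$
Since $u$ is Hölder continuous, $g$ is bounded. At infinity,
$$g(w)=\frac c{2\pi w^2}\int u+O(w^{-3}).\tag{4.3}$$
For $\deg p\le1$, the function $\widetilde F=e^{-g}F$ therefore has the form $p+\mathcal C\widetilde m$.

Use $U_\pm=\pm\mathsf P_\pm u$ and $U(x\pm ic)=\pm K\mathsf P_\pm u$. The jump matrix of $\widetilde F$ is then
$$\widetilde G=\begin{pmatrix}s_1&\vartheta e^{-i\Theta}\\-\vartheta e^{i\Theta}&s_2\end{pmatrix},\qquad s_1=(1-\vartheta)e^u,\quad s_2=(1+\vartheta)e^{-u},$$
where $\Theta$ is real, $\Theta(0)=\alpha$ and $\Theta'=R-Au$. By Lemma 4 and (3.1),
$$\tfrac12(1-\vartheta)\le s_1,s_2\le2,\qquad s_1\ge\tfrac13\ \text{ for }|x|>a,\qquad s_2\ge1\ \text{ for }|x|>q.\tag{4.4}$$
Moreover $\Theta=\alpha$ on $(-a,a)$, and $|\widetilde G-I|\le Ce^{-x^2}$.

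Our aim is a uniform lower bound for $T=C_+-\widetilde GC_-$. We first omit $\mathsf B$.

**Lemma 6.** $\|m\|\le C\|\mathsf P_+m+\widetilde G\mathsf P_-m\|$, uniformly in $R$, $\alpha$ and large $\beta$.

*Proof.* Suppose $\theta'$ is nonnegative, monotone, smooth, and constant near $\pm\infty$. Integration by parts bounds the Fourier transform of $e^{-i\theta}$ at $k>0$ by the total variation of $(\theta'+k)^{-1}$, hence by $1/k$. In Fourier variables, $\mathsf P_+e^{-i\theta}\mathsf P_-$ thus has kernel at most $1/(2\pi(k+k'))$ in modulus. Hilbert's inequality gives
$$\|\mathsf P_+e^{-i\theta}\mathsf P_-\|\le\tfrac12.$$
By strong limits this holds for every bounded monotone $\theta'\ge0$. So $e^{-i\theta}$ maps each vector of $\operatorname{ran}\mathsf P_-$ to within angle $\pi/6$ of that subspace.

If instead $\theta'\ge0$ is bounded and nondecreasing in $|x|$, split it as $\theta'1_{x>0}+\theta'1_{x<0}$. The two angles add to at most $\pi/3$. Hence $\|\mathsf P_-e^{-i\theta}Y\|\ge\frac12\|Y\|$ for $Y\in\operatorname{ran}\mathsf P_-$.

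Take $\theta'=\min(\Theta',j)$ on $J$ and $\theta'=j$ off $J$, and let $j\to\infty$. This gives
$$\|\mathsf P_-(1_Je^{-i\Theta}Y)\|\ge\tfrac12\|Y\|-\|1_{J^c}Y\|.\tag{4.5}$$

Let $\xi=(X,Y)^T\in\operatorname{ran}\mathsf P_-$ have norm one, and suppose $\eta=\|\mathsf P_-\widetilde G\xi\|\le1$. Then
$$\int(s_1|X|^2+s_2|Y|^2)=\operatorname{Re}\langle\widetilde G\xi,\xi\rangle\le\eta.$$
By (4.4), $\|1_{J^c}Y\|\le\sqrt\eta$, and in $L^2$
$$\widetilde G\xi=(1_Je^{-i\Theta}Y,\,-e^{i\alpha}X)^T+O(\sqrt\eta).$$
Applying $\mathsf P_-$ and (4.5) gives $\|X\|+\|Y\|\le C\sqrt\eta$. Thus $\eta$ is bounded below. This bounds $\mathsf P_-m$, and then $\mathsf P_+m$, as required. ∎

**Lemma 7.** Let $F=\mathcal Cm$ with $m$ supported in $[-a,a]$. Write $X(w)=F(w+\frac{ic}2)$ and $Y(w)=F(w-\frac{ic}2)$. If
$$X_+=e^{-i\alpha}Y_-,\qquad Y_+=-e^{i\alpha}X_-\qquad\text{on }(-a,a),$$
then $m=0$.

*Proof.* We may assume $a>0$. The two functions
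$$(X\pm ie^{-i\alpha}Y)\Big(\frac{w-a}{w+a}\Big)^{\pm1/4}$$
have no jump and are locally of Hardy class $H^1$. They are therefore analytic near $[-a,a]$. It follows that $F$ is continuous up to each side of the open slits $(-a,a)\pm ic/2$, and is $O(|w-w_0|^{-1/4})$ at each tip $w_0$.

Let $w(\zeta)$ map an annulus $b<|\zeta|<1/b$ conformally onto the sphere minus the two slits, with $w(1/\bar\zeta)=\overline{w(\zeta)}$. Put
$$\Phi(\zeta)=\zeta\,w'(\zeta)\,F(w(\zeta))^2.$$
This function is holomorphic because $F(\infty)=0$. It is bounded because $w-w_0$ vanishes to second order at the preimage of each tip.

The boundary points $be^{i\theta}$ and $e^{i\theta}/b$ have conjugate images, which differ by a constant. So $\zeta w'$ takes the same value at both. The jump conditions then give $\Phi(e^{i\theta}/b)=e^{\pm2i\alpha}\Phi(be^{i\theta})$, with a fixed sign. Comparing Laurent coefficients shows that $\Phi$ is constant.

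On a circle $|\zeta|=b'\in(b,1)$, the function $\zeta w'$ has winding number $\pm1$, the turning number of a Jordan curve. If the constant were nonzero, $\Phi$ would have odd winding number on that circle, which is impossible. Hence $F=0$. ∎

**Lemma 8.** If $R$ and $\beta$ are large enough, then $\|m\|\le C\|Tm\|$, uniformly in $R,\beta,\alpha$.

*Proof.* Otherwise there are $R_n,\beta_n\to\infty$, phases $\alpha_n$, and unit vectors $m_n$ with $T_nm_n\to0$. Passing to a subsequence, assume $\alpha_n\to\alpha$, $a_n\to a$ and $m_n\rightharpoonup m$. Then $\mathsf Bm_n\to\mathsf Bm$ boundedly and locally uniformly. Write $C_\pm m_n=(X_\pm,Y_\pm)^T$. We identify $m$ in three regions.

*For $|x|>q$,* we have $\widetilde G_n\to I$ locally uniformly. So $m=0$ there.

*For $|x|<a$,* Lemma 4 and (3.1) give $s_1,s_2\to0$ and $\vartheta\to1$ locally uniformly. So $\mathcal Cm$ satisfies the jump conditions of Lemma 7.

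*For $a<|x|<q$,* we have $s_1\to1$, $s_2\to0$, $\vartheta\to1$ and $\Theta_n'\to\infty$, all locally uniformly. The relation $T_nm_n\to0$ gives, locally in $L^2$,
$$X_+-X_-=e^{-i\Theta_n}Y_-+o(1),\qquad Y_+-Y_-=-e^{i\Theta_n}X_++o(1).\tag{4.6}$$
Let $\varphi$ be a test function supported in one component of this region. Since $\Theta_n'$ is monotone there, integration by parts gives
$$\varphi e^{\pm i\Theta_n}\rightharpoonup0,\qquad\|\mathsf P_\mp(\varphi e^{\pm i\Theta_n})\|\to0.$$
Apart from the locally convergent terms $\mathsf Bm_n$, we have $Y_-\in\operatorname{ran}\mathsf P_-$ and $X_+\in\operatorname{ran}\mathsf P_+$. So both right sides in (4.6) tend weakly to zero, and $m=0$ in this region too.

Lemma 7 now gives $m=0$ everywhere. By dominated convergence, $(I-\widetilde G_n)\mathsf Bm_n\to0$ in $L^2$. Hence $\mathsf P_+m_n+\widetilde G_n\mathsf P_-m_n\to0$, contradicting Lemma 6. ∎

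*Proof of Proposition 5.* By Lemma 8, problem (4.1) has no nonzero solution with $p=0$. So $\Delta\ne0$.

For $p=1$ or $p=w$ we have $T\widetilde m=(\widetilde G-I)\vec p$, so $\|\widetilde m\|\le C$. Since $\widetilde m=(\widetilde G-I)(\vec p+C_-\widetilde m)$, its zeroth and first moments are $O(1)$. The corresponding coefficients of $\widetilde F$ at infinity are therefore $O(1)$. From $F=e^g\widetilde F$, (4.2) and (4.3) we obtain
$$\partial_R\log\Delta=-\frac1{2\pi}\int u+O(1).$$

As $\beta\to\infty$, $\Delta(R_0,\alpha)$ converges uniformly in $\alpha$ to its value at $\beta=\infty$, which is nowhere zero. The denominator in (2.5) also has a nonzero limit. Enlarging $\beta_0$ and integrating with (3.5), we get $\log|\Delta|=-S+O(R)$.

Finally, $\Delta$ is real, continuous and nonzero, so its sign does not depend on $\alpha$. The sign is positive because $\widetilde P\ge0$. Thus there is no cancellation in (2.5). ∎

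## 5. Removing the endpoint particles

Constants in this section are uniform in $R$, in $\beta>2$ and in large $L$. Distances are measured on the ring.

Let $\mathcal H=H-\mu N$ on Fock space. For $\beta<\infty$, let $\Omega$ be the square root of the Gibbs density matrix, with the Hilbert–Schmidt norm. For $\beta=\infty$, let $\Omega$ be the positive ground state, and replace $\mu$ by $3c\rho$ in this section. In both cases $\widetilde P_L$ is given by (2.1) with $\Psi=\Omega$.

For $0<\tau\le1$, the kernel or function $\Omega_\tau=e^{\tau\mathcal H}\Omega$ is pointwise nonnegative. Write $\preceq$ for pointwise domination of kernels. We use three basic estimates.

**Domination.** Dropping the interaction between $n$ particles and the others in the Feynman–Kac formula gives
$$\psi(x_1)\cdots\psi(x_n)e^{-\tau\mathcal H}\preceq e^{n\mu\tau}e^{-\tau\mathcal H}\int e^{-\tau H_n}(x,y)\,\psi(y_1)\cdots\psi(y_n)\,dy.\tag{5.1}$$
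Here $H_n$ acts on unsymmetrized functions. Its heat kernel is at most the product of the free heat kernels $p_\tau$.

**Interpolation.** If $B$ does not increase the particle number, then
$$\|e^{-\tau\mathcal H}B\Omega_\tau\|\le\|B\Omega\|^{1-2\tau/\beta}\,\|B^*\Omega\|^{2\tau/\beta}.\tag{5.2}$$
For $\beta<\infty$ this is Hölder's inequality in the eigenbasis. For $\beta=\infty$ it follows from the bound $E_n\le E_{n-1}+2c(n-1)/L$ on ground-state energies. That bound comes from a trial function constant in $x_n$, which is allowed because the unsymmetrized ground state is bosonic.

**Moments.** Let $M$ count the particles in $[0,1]$. Put $\gamma_x(y)=e^{-|y-x|}$, and let $Y_x$ be the sum of $\gamma_x$ over the particles. Translation invariance and Minkowski's inequality give $\|Y_x\|_n\le C\|M\|_n$.

Let $B=\prod_{j=1}^n\psi(f_j)$, where $0\le f_j\le t\gamma_{x_j}$ and $\int f_j\le2$. Cauchy–Schwarz and Hölder give
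$$\|B\Omega\|^2\le(2t)^n\,\mathbb E\prod_jY_{x_j}\le(Ct)^n\,\mathbb EM^n.$$
Normal ordering $BB^*$ produces $\binom nk^2(n-k)!\le\binom nkn^{n-k}$ terms with $n-k$ contractions, and each contraction is at most $2t$. Thus
$$\|B\Omega\|^2,\ \|B^*\Omega\|^2\le(Ct)^n\,\mathbb E(M+n)^n.\tag{5.3}$$

**Lemma 9.** $\mathbb EM^n\le(Cn)^n$ for all $n\ge1$.

*Proof.* Fix $\Lambda>0$ and let $W=\sum_j|x_j|$. The Neumann ground-state energy of two particles in a cell of length $\eta$ is asymptotic to $2c/\eta$ as $\eta\to0$. Divide $[-2\Lambda,2\Lambda]$ into $k$ cells so short that this energy exceeds $4\Lambda$. Neumann bracketing, with the particles in each cell grouped into pairs, gives
$$H_n+W\ge2\Lambda(n-k)\ge\Lambda n\qquad\text{for }n\ge2k.$$
Using the free $L^1\to L^2$ and $L^2\to L^\infty$ bounds for time $1/4$ each, we get $e^{-(H_n+W)}(x,y)\le C^ne^{-\Lambda n/2}$.

For $x\in[0,1]^n$, Cauchy–Schwarz in the Feynman–Kac formula now gives
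$$e^{-H_n}(x,y)\le\big[e^{-(H_n+W)}(x,y)\big]^{1/2}\big[e^{\sum\partial_j^2+W}(x,y)\big]^{1/2}\le C^ne^{-\Lambda n/4}\prod_j\gamma_0(y_j),$$
with $C$ independent of $\Lambda$. Let $M^{(n)}=M(M-1)\cdots(M-n+1)$. By (5.1)–(5.3) with $\tau=1$,
$$\mathbb EM^{(n)}=\int_{[0,1]^n}\|\psi(x_1)\cdots\psi(x_n)\Omega\|^2dx\le C^ne^{-\Lambda n/2}\,\mathbb E(M+n)^n.$$
Choose $\Lambda$ with $Ce^{-\Lambda/2}\le1/6$. Since $(M+n)^n\le3^n(n^n+M^{(n)})$, and all moments are finite at finite $L$, we obtain $\mathbb EM^{(n)}\le n^n$. This proves the lemma for $n\ge2k$. Smaller $n$ follow from Hölder's inequality. ∎

**Proposition 10.** For $R\ge3$, $p\ge4$ and $0<\tau\le1/p$,
$$\widetilde P_L(R,\beta)\le e^{Cp/\sqrt\tau}\Big(P_L(R-2,\beta)^{1-2/p}+R^2e^{-1/(16\tau)}\Big).$$

*Proof.* With $t=C\tau^{-1/2}$ we have
$$p_\tau(x-y)\le t\,e^{-|x-y|^2/(8\tau)}\gamma_x(y).\tag{5.4}$$
Put $n=n_0+n_1$ and $B=\psi(p_\tau)^{n_0}\psi(p_\tau(\cdot-R))^{n_1}$. Let $N'$ count the particles in $(1,R-1)$, and let $\Pi'$ project onto $N'=0$. Since $1\preceq\Pi'+N'$, (5.1) gives
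$$\|\Pi\psi(0)^{n_0}\psi(R)^{n_1}\Omega\|\le e^{n\mu}\Big(\|e^{-\tau\mathcal H}\Pi'B\Omega_\tau\|+\|\Pi e^{-\tau\mathcal H}N'B\Omega_\tau\|\Big).\tag{5.5}$$

*The first term.* By Jensen's inequality, $\|\Pi'B\Omega\|^2$ is at most the expected sum, over $n$-tuples of distinct particles, of the product of the $n$ heat kernels, restricted to the event that all other particles avoid $(1,R-1)$. Either $N'=0$, or a selected particle lies in $(1,R-1)$. In the second case (5.4) supplies a factor $e^{-1/(8\tau)}$. Hölder's inequality and Lemma 9 therefore give
$$\|\Pi'B\Omega\|^2\le t^n\,\mathbb E\big[(1_{N'=0}+e^{-1/(8\tau)})Y_0^{n_0}Y_R^{n_1}\big]\le(Ctp)^nn!\,\big(P_L(R-2,\beta)^{1-1/p}+e^{-1/(8\tau)}\big).$$
By positivity and (5.3), $\|B^*\Pi'\Omega\|^2\le\|B^*\Omega\|^2\le(Ct)^nn!$. Since $2\tau/\beta\le1/p$, inequality (5.2) bounds the square of the first term in (5.5) by
$$(Ctp)^nn!\,\big(P_L(R-2,\beta)^{1-2/p}+e^{-1/(16\tau)}\big).$$

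*The second term.* Write $N'=\int_1^{R-1}\psi^*(y)\psi(y)\,dy$ and apply the adjoint of (5.1) to $\psi^*(y)$. The projection $\Pi$ forces this particle to travel a distance at least one. By (5.4),
$$\Pi e^{-\tau\mathcal H}N'\preceq Ct\,e^{-1/(8\tau)}\sum_{1\le k\le R}\psi^*(\gamma_k)\,e^{-\tau\mathcal H}\,\psi(\gamma_k).$$
For any $\Xi$ we have $\|\psi^*(\gamma_k)\Xi\|^2\le\|\Xi\|^2+\|\psi(\gamma_k)\Xi\|^2$. Also $\psi(\gamma_k)e^{-\tau\mathcal H}\preceq Ce^{-\tau\mathcal H}\psi(\gamma_k)$, by (5.1) and $p_\tau*\gamma_k\le C\gamma_k$.

Now (5.2), (5.3) and Lemma 9 bound the square of the second term in (5.5) by
$$CR^2t^2e^{-1/(4\tau)}(Ct)^{n+2}(n+2)!\le CR^2e^{-1/(16\tau)}(Ct)^nn!.$$

Insert both bounds in (2.1). Since $\sum_{n_0+n_1=n}(n_0!\,n_1!)^{-2}\le4^n/n!^2$, the sum over $n$ contributes at most $Ce^{Ctp}$. ∎

*Proof of Theorem 1.* The upper bound follows from (2.6) and Proposition 5. The estimate $S\asymp R\min(R,\beta)$ was proved in Section 3.

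Convexity and $0\le S\le CR^2$ give $S(R+2,\beta)\le S+CR$. Since also $R\le CS$, (2.6) and Proposition 5 yield
$$\liminf_L\widetilde P_L(R+2,\beta)\ge e^{-S-CR}\ge e^{-C_1S}.$$
Apply Proposition 10 at $R+2$, with $p=S^{1/4}$ and $\tau=1/(32C_1S)$. The prefactor is $e^{O(S^{3/4})}$, and the error term is negligible compared with $e^{-C_1S}$ when $R$ is large. Therefore
$$(1-2S^{-1/4})\liminf_L\log P_L(R,\beta)\ge-S-CR-CS^{3/4}.$$
Dividing by $1-2S^{-1/4}$ gives the lower bound. ∎
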